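\documentclass[a4paper,10pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
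\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Universal dynamics and chaotic attractors in a three-dimensional chemotaxis system with logistic source}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent{\bf Abstract.}
We consider the Neumann problem for
\begin{align*}
u_t&=\Delta u-\na\cdot(u\na v)+\kappa u-\mu u^2,\\
v_t&=\Delta v-v+u
\end{align*}
in smooth bounded domains $\Om\subset\R^3$. Fix any constants $(\kappa,\mu)$ that admit a Turing instability, apart from one explicit curve. We prove that every smooth dissipative ordinary differential equation, of any dimension, is realized with arbitrary accuracy on an exponentially attracting invariant manifold, by the choice of $\Om$ alone. For every $\mu\in(0,1)$ and $\kappa$ slightly above the Turing threshold, $\Om$ can be taken strictly convex and close to a ball. In particular, the system has chaotic attractors of arbitrarily large dimension.\\
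{\bf Keywords:} chemotaxis, logistic source, chaos, invariant manifold, Neumann spectrum\\
{\bf MSC:} 35B41 (primary), 35K51, 35P05, 37D45, 37L10, 92C17
\end{abstract}

\section{Introduction}
Since the work of Keller and Segel \cite{KS}, cross-diffusion systems have been used to describe cells that follow a signal which they produce themselves. When birth and death are included, the simplest such model is
\begin{equation}\label{eq:sys}
\begin{aligned}
u_t&=\Delta u-\na\cdot(u\na v)+\kappa u-\mu u^2,\\
v_t&=\Delta v-v+u,\\
\partial_\nu u|_{\partial\Om}&=\partial_\nu v|_{\partial\Om}=0,\qquad (u,v)(\cdot,0)=(u_0,v_0),
\end{aligned}
\end{equation}
in a smooth bounded domain $\Om$, with constants $\kappa,\mu>0$.

A good deal is known about existence. In the plane, solutions are global and there is an exponential attractor \cite{OTYM}. In convex three-dimensional domains, classical solutions are global and bounded if $\mu>\frac34$, see \cite{W10,Jiang}. For arbitrary $\mu>0$, Lankeit \cite{L} constructed global weak solutions. He showed that in dimension three, for small $\kappa$, they become smooth and enter a small absorbing set. A four-dimensional counterpart, with precise asymptotics, is given in \cite{TZK}.

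The behaviour for large times is understood mainly in cases where solutions converge to a constant \cite{W14,HZ,TZK}. The positive constant state $u=v=u_*:=\kappa/\mu$ is linearly unstable in some domain exactly if
\begin{equation}\label{eq:turing}
0<\mu<1\qquad\text{and}\qquad \kappa>\kappa_T(\mu):=\frac{\mu}{(1-\sqrt\mu)^2}.
\end{equation}
For the unstable regime there are results on nonconstant steady states \cite{TW,KOST} and lower bounds for the dimension of the attractor \cite{ATEYM}. Oscillations and spike dynamics have been studied by bifurcation analysis, asymptotic expansions and numerics \cite{EIM,KWA}. The simulations of Painter and Hillen \cite{PH} show sustained spatio-temporal chaos. Lankeit \cite{L} points to this richness and to the lack of rigorous information on the long-time behaviour. We know of no proof, in any dimension, that \eqref{eq:sys} has a chaotic invariant set.

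In this article we show that in dimension three the system has chaotic attractors, and indeed that it reproduces every robust finite-dimensional dynamical behaviour. We use the phase space
\[
\X=\{(u,v)\in H^2(\Om)\times H^3(\Om):\ \partial_\nu u=\partial_\nu v=0\text{ on }\partial\Om\}.
\]
Let $B$ be the open unit ball of $\R^d$. We call a vector field $f$ \emph{dissipative} if $f(x)\cdot x<0$ for $|x|=1$.

\begin{definition}\label{def:realize}
Let $d,r\in\N$ and $\eta>0$, and let $f\in C^\infty(\R^d;\R^d)$ be dissipative. We say that \eqref{eq:sys} {\bf realizes} $f$ in $\Om$ with accuracy $\eta$ in $C^r$ if there are a dissipative field $f_*$ with $\|f_*-f\|_{C^r(\overline B)}<\eta$, a $C^r$ embedding $\Phi\colon\overline B\to\X$, an open set $\cU\subset\X$ containing $\Phi(B)$, and constants $\omega,C>0$ with the following properties.
\begin{itemize}
\item[(i)] If $x'=\omega f_*(x)$ and $x(0)\in B$, then $t\mapsto\Phi(x(t))$ solves \eqref{eq:sys}.
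\item[(ii)] For every $(u_0,v_0)\in\cU$, the solution of \eqref{eq:sys} is global, classical, positive and bounded, and there is $x$ as in (i) with
\[
\|(u,v)(t)-\Phi(x(t))\|_\X\le Ce^{-t/C}\dist_\X\big((u_0,v_0),\Phi(B)\big)\qquad\text{for all }t\ge0.
\]
\end{itemize}
\end{definition}

In our first result the equations are fixed, and only the domain depends on $f$.

\begin{theorem}\label{thm:one}
Let $\kappa$ and $\mu$ satisfy \eqref{eq:turing} and
\begin{equation}\label{eq:generic}
(2-11\mu)\kappa\neq2\mu.
\end{equation}
Then for all $d,r,\eta,f$ as in Definition \ref{def:realize} there is a smooth bounded domain $\Om\subset\R^3$ in which \eqref{eq:sys} realizes $f$ with accuracy $\eta$ in $C^r$.
\end{theorem}

These domains consist of chambers joined by thin tubes. Near the threshold no such geometry is needed, and the same holds in the convex setting of \cite{L,W10}.

\begin{theorem}\label{thm:two}
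Let $\mu\in(0,1)$, and let $d,r,\eta,f$ be as in Definition \ref{def:realize}. There is $\kappa_1>\kappa_T(\mu)$ such that for every $\kappa\in(\kappa_T(\mu),\kappa_1)$ the system \eqref{eq:sys} realizes $f$ with accuracy $\eta$ in $C^r$ in a strictly convex domain $\Om\subset\R^3$ with real-analytic boundary. Up to a dilation, $\partial\Om$ is $\eta$-close to the unit sphere in $C^r$.
\end{theorem}

By a hyperbolic attractor we mean a compact invariant set that is uniformly hyperbolic and asymptotically stable.

\begin{corollary}\label{cor:chaos}
Let $\Lambda$ be a hyperbolic attractor of a smooth vector field on some $\R^d$. For parameters and suitable domains as in Theorem \ref{thm:one}, and also as in Theorem \ref{thm:two}, the system \eqref{eq:sys} has a compact, asymptotically stable invariant set in $\X$ on which its flow is orbit equivalent to the flow on $\Lambda$.

In particular, \eqref{eq:sys} can have any finite number of asymptotically stable periodic orbits. It can also have attractors of arbitrarily large dimension on which the flow is transitive, has dense periodic orbits and has positive topological entropy.
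\end{corollary}

\begin{remark}
For $\mu\in(\frac34,1)$, the attractors in convex domains occur in a regime where all classical solutions are global and bounded. For $\mu=\frac14$, the threshold $\kappa_T=1$ separates the two extreme kinds of behaviour. Indeed, positive classical solutions satisfy the known identity (cf.\ \cite{HZ})
\begin{align*}
\frac{d}{dt}\int_\Om\Big(u-u_*\log u+\frac{u_*}8(v-u_*)^2\Big)
={}&-u_*\int_\Om\Big|\frac{\na u}u-\frac{\na v}2\Big|^2-\frac{u_*}4\int_\Om\Big(v-\frac{u+u_*}2\Big)^2\\
&-\Big(\mu-\frac{u_*}{16}\Big)\int_\Om(u-u_*)^2 .
\end{align*}
So for $\mu=\frac14$ and $\kappa<1$, every bounded positive classical solution converges to $(u_*,u_*)$ in every domain, whereas Theorem \ref{thm:one} applies to every $\kappa>1$.
\end{remark}

\begin{remark}
Our attractors lie close to $(u_*,u_*)$, and they need not attract all solutions. We do not treat dimensions one and two, so the large-amplitude chaos on an interval seen in \cite{PH} remains unproved. Condition \eqref{eq:generic} excludes at most one $\kappa$ for each $\mu$, and none if $\mu\ge\frac2{11}$. We do not know whether it is necessary.
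\end{remark}

The realization of vector fields on invariant manifolds of parabolic equations goes back to Pol\'a\v cik and others, see \cite{P,DP}. Vakulenko \cite{V00,V18} developed it for systems, using slow--fast embeddings into quadratic equations. In those works the target is encoded in the nonlinearity or in space-dependent coefficients, and \eqref{eq:sys} offers neither.

Our proof has two parts. First, under \eqref{eq:turing} exactly two values $q_1,q_2$ of a Neumann eigenvalue make the corresponding mode neutral. The quadratic interaction of such modes is determined by the triple products $\int_\Om\phi_i\phi_j\phi_k$ of the eigenfunctions, and under \eqref{eq:generic} it is not of gradient type. In Sections \ref{sec:modes}--\ref{sec:red} we show that free choice of eigenvalues and triple products then yields arbitrary dynamics.

Second, in Sections \ref{sec:degree}--\ref{sec:ball} we construct domains in which these quantities are prescribed. Here we build on the method of Colin de Verdi\`ere \cite{CdV87,CdV88} for prescribing eigenvalues, including his use of complete graphs and of products of spherical harmonics. What we add is the simultaneous control of triple products.

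\section{The neutral modes}\label{sec:modes}
We assume \eqref{eq:turing} from now on. For $W=(W_1,W_2)=(u-u_*,v-u_*)$, the system reads
\[
W_t=\cA W+\cB(W),\qquad \cB(W)=\big(-\na\cdot(W_1\na W_2)-\mu W_1^2,\ 0\big).
\]
On multiples of a Neumann eigenfunction with $-\Delta\phi=\lambda\phi$, the linear part $\cA$ acts as the matrix
\[
A(\lambda)=\begin{pmatrix}-\lambda-\kappa&u_*\lambda\\1&-\lambda-1\end{pmatrix},
\quad\text{with eigenvalues}\quad
s_\pm(\lambda)=-\lambda-\tfrac{1+\kappa}2\pm\sqrt{\tfrac{(\kappa-1)^2}4+u_*\lambda}.
\]
We have $\det A(\lambda)=(\lambda-q_1)(\lambda-q_2)$, where
\begin{equation}\label{eq:q}
q_1q_2=\kappa,\qquad(1+q_1)(1+q_2)=u_* .
\end{equation}
Condition \eqref{eq:turing} says that $q_1,q_2$ are positive and distinct. Let $q_-$ be the smaller and $q_+$ the larger of them. Then $s_+$ has simple zeros at $q_\pm$ and is negative on $[0,\infty)\setminus[q_-,q_+]$, and $s_+(\lambda)/\lambda\to-1$ as $\lambda\to\infty$. An eigenvector for $s_+$ is $(b(\lambda),1)$ with $b(\lambda)=1+\lambda+s_+(\lambda)$.

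We label the roots so that
\begin{equation}\label{eq:label}
(1-q_2)(1+q_2-2q_1)\ne0.
\end{equation}
This is possible. Otherwise one of the equations $q_2=1$, $2q_1=1+q_2$ would hold together with one of $q_1=1$, $2q_2=1+q_1$, and each of the four combinations gives $q_1=q_2=1$.

For even $N$, put $\iota(i)=1$ if $i\le N/2$ and $\iota(i)=2$ if $N/2<i\le N$. A \emph{tensor} is a real array $T=(T_{ijk})_{i,j,k\le N}$ that is symmetric in all indices.

\begin{definition}\label{def:versal}
Let $\cF$ be the family of images of a smooth bounded domain in $\R^3$ under a $C^\infty$-compact set of diffeomorphisms. We call $\cF$ {\bf $N$-versal} if there is $\delta_*>0$ with the following property. For all numbers $\lambda_1,\dots,\lambda_N$ with $|\lambda_i-q_{\iota(i)}|<\delta_*$ and all tensors with $|T|<\delta_*$, some $\Om\in\cF$ has an orthonormal basis $(\phi_i)_{i\in\N}$ of Neumann eigenfunctions with eigenvalues $(\lambda_i)_{i\in\N}$, such that
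\[
\int_\Om\phi_i\phi_j\phi_k=T_{ijk}\quad\text{for }i,j,k\le N,\qquad
\dist(\lambda_i,[q_-,q_+])\ge\delta_*\quad\text{for }i>N.
\]
\end{definition}

For the rest of this section let $\Om$ and $\phi_i$ be as in this definition, with $\delta_*<q_-/2$. Put $\varpi_i=u_*\lambda_i$ if $\lambda_i>0$, and $\varpi_i=\kappa$ if $\lambda_i=0$. In terms of the Fourier coefficients $W_{1i},W_{2i}$ of $W$, we define
\[
\|W\|_\X^2=\sum_i(1+\lambda_i)^2(W_{1i}^2+\varpi_iW_{2i}^2),\qquad
\|W\|_{\X_0}^2=\sum_i(1+\lambda_i)(W_{1i}^2+\varpi_iW_{2i}^2).
\]
By elliptic regularity these norms are equivalent to those of $H^2\times H^3$ and $H^1\times H^2$, uniformly over $\cF$. Let $E_i=(b(\lambda_i),1)\phi_i$ for $i\le N$. Let $\X^s$ and $\X_0^s$ be the orthogonal complements of these vectors in $\X$ and $\X_0$. The two orthogonal decompositions agree, and we write them as $W=\sum_{i\le N}(\pi_iW)E_i+\Pi W$.

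\begin{lemma}\label{lem:linear}
The decomposition is invariant under $\cA$. There are $s_*,C>0$, independent of $\lambda_1,\dots,\lambda_N$ and $T$, such that $\cB\colon\X\to\X_0$ is a quadratic map of norm at most $C$ and
\[
\|e^{t\cA}\Pi W\|_\X\le e^{-s_*t}\|W\|_\X,\qquad
\|e^{t\cA}\Pi W\|_\X\le(s_*t)^{-\frac12}e^{-s_*t/2}\|W\|_{\X_0}\qquad\text{for }t>0.
\]
\end{lemma}
\begin{proof}
If $\lambda_i>0$, then $A(\lambda_i)$ is symmetric for the scalar product with weights $(1,\varpi_i)$. This gives the invariance. On $\X^s$, the $i$-th mode has growth rate $s_-(\lambda_i)$ if $i\le N$, and at most $s_+(\lambda_i)$ if $i>N$ and $\lambda_i>0$. For $\lambda_i=0$, the quadratic form of $A(0)$ is $-\kappa(W_{1i}^2-W_{1i}W_{2i}+W_{2i}^2)$, which is negative definite.

Hence, for some $s_*>0$, the $i$-th mode is damped by the factor $e^{-s_*(1+\lambda_i)t}$. Both estimates follow, since $\sqrt z\,e^{-z/2}\le1$ for $z\geq0$. The bound on $\cB$ holds because $H^2(\Om)$ is an algebra.
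\end{proof}

For $l,m,n\in\{1,2\}$ we define
\[
\gamma_{lmn}=\frac{q_l(2+q_m+q_n)-(q_m-q_n)^2}4-\mu(1+q_m)(1+q_n),\qquad
\Gamma_{lmn}=\frac{\gamma_{lmn}}{1+\kappa+2q_l}.
\]

\begin{lemma}\label{lem:quadratic}
As $\lambda_i\to q_{\iota(i)}$ for all $i\le N$,
\[
\pi_i\cB\Big(\sum_{j\le N}a_jE_j\Big)=\sum_{j,k\le N}\big(\Gamma_{\iota(i)\iota(j)\iota(k)}+o(1)\big)T_{ijk}a_ja_k .
\]
Moreover, $\Gamma_{111}\ne0$ and $\Gamma_{211}\neq0$. If \eqref{eq:generic} holds, then
\begin{equation}\label{eq:det}
\Gamma_{112}\Gamma_{212}-\Gamma_{122}\Gamma_{211}\ne0.
\end{equation}
\end{lemma}
\begin{proof}
Evaluating $\int_\Om\phi_j\Delta(\phi_i\phi_k)$ by Green's formula and by the product rule gives
\[
-\int_\Om\phi_i\na\cdot(\phi_j\na\phi_k)=\int_\Om\phi_j\na\phi_i\cdot\na\phi_k=\tfrac12(\lambda_i+\lambda_k-\lambda_j)T_{ijk}.
\]
With $b_i=b(\lambda_i)$, it follows that
\[
\pi_i\cB\Big(\sum_ja_jE_j\Big)=\frac{b_i}{b_i^2+u_*\lambda_i}\sum_{j,k}\Big(\frac{b_j(\lambda_i+\lambda_k-\lambda_j)}2-\mu b_jb_k\Big)T_{ijk}a_ja_k .
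\]
We symmetrize in $j,k$ and use $b(q_l)=1+q_l$ and $u_*q_l=(q_l+\kappa)(1+q_l)$. This gives the first claim.

By \eqref{eq:q}, $\mu=\frac{q_1q_2}{(1+q_1)(1+q_2)}$, so that
\[
\gamma_{111}=\frac{q_1(1+q_1)(1-q_2)}{2(1+q_2)},\quad
\gamma_{211}=\frac{q_2(1+q_1)(1+q_2-2q_1)}{2(1+q_2)},\quad
\gamma_{112}=\frac{2q_1-q_1q_2-q_2^2}4 .
\]
The first two are nonzero by \eqref{eq:label}. Exchanging $q_1$ and $q_2$ turns $\gamma_{211}$ into $\gamma_{122}$ and $\gamma_{112}$ into $\gamma_{212}$. With $S=q_1+q_2=\kappa/\mu-1-\kappa$ we obtain
\begin{align*}
16(\gamma_{112}\gamma_{212}-\gamma_{122}\gamma_{211})
&=(4\kappa-2S^3+4S\kappa+\kappa S^2)-4\kappa(1-S+9\kappa-2S^2)\\
&=(S^2-4\kappa)(9\kappa-2S)=(q_1-q_2)^2\,\frac{2\mu-(2-11\mu)\kappa}{\mu}.\qedhere
\end{align*}
\end{proof}

\section{Embedding a vector field into the amplitude equations}\label{sec:embed}
Lemma \ref{lem:quadratic} leads to the amplitude equations
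\begin{equation}\label{eq:amp}
\dot a_i=\sigma_ia_i+\sum_{j,k\le N}\Gamma_{\iota(i)\iota(j)\iota(k)}T_{ijk}a_ja_k,\qquad i\le N,
\end{equation}
in which $\sigma\in\R^N$ and $T$ are at our disposal. Dots denote derivatives with respect to a time variable $\tau$.

Condition \eqref{eq:det} allows one group of modes to drive another without feedback. For this we hold two auxiliary modes, one of each type, near large constant values, and balance their effects against each other.

\begin{lemma}\label{lem:second}
Assume \eqref{eq:generic}. Let $D\in\N$ and $N=2D+2$, and let $Q\colon\R^D\to\R^D$ be a polynomial map of degree at most two. For each $\vartheta\in(0,1)$ there are $\sigma$, $T$ and affine coordinates $(X,Z,\alpha,\beta)\in\R^D\times\R^D\times\R\times\R$ in which \eqref{eq:amp} reads
\[
\dot X=Z+O(\vartheta),\quad \dot Z=-2Z+Q(X)+O(\vartheta),\quad
\dot\alpha=-2\alpha+O(\vartheta),\quad\dot\beta=-2\beta+O(\vartheta).
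\]
Here $O(\vartheta)$ denotes polynomials of degree at most two whose coefficients are bounded by a constant times $\vartheta$.
\end{lemma}
\begin{proof}
Write $a=(a',a'')\in\R^{D+1}\times\R^{D+1}$ and $\sigma=(\sigma',\sigma'')$. Choosing $T$ amounts to choosing the cubic form $P=\frac13\sum T_{ijk}a_ia_ja_k$. Let $P=P_{30}+P_{21}+P_{12}$, where $P_{lm}$ has degree $l$ in $a'$ and degree $m$ in $a''$. With componentwise products $\sigma'a'$ and $\sigma''a''$, \eqref{eq:amp} becomes
\begin{align*}
\dot a'&=\sigma'a'+\na_{a'}(\Gamma_{111}P_{30}+\Gamma_{112}P_{21}+\Gamma_{122}P_{12}),\\
\dot a''&=\sigma''a''+\na_{a''}(\Gamma_{211}P_{21}+\Gamma_{212}P_{12}).
\end{align*}
By \eqref{eq:det} there are $g_1,g_2\in\R$ with
\[
\Gamma_{112}g_1+\Gamma_{122}g_2=1,\qquad\Gamma_{211}g_1+\Gamma_{212}g_2=0.
\]
Let $\hat Q$ be the homogeneous quadratic map with $\hat Q(X,1)=Q(X)$. We substitute $a'=(X,\vartheta^{-5}\hat\alpha)$ and $a''=(\vartheta Z,\vartheta^{-2}\hat\beta)$, and choose $\sigma'=(0,\dots,0,2)$, $\sigma''=(-2,\dots,-2)$ and
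\[
P_{30}=-\frac{2\vartheta^{-10}\hat\alpha^3}{3\Gamma_{111}},\quad
P_{21}=g_1\hat\alpha\,X\cdot Z+\frac{\vartheta^2Z\cdot\hat Q(X,\hat\alpha)+2\vartheta^{-4}\hat\alpha^2\hat\beta}{\Gamma_{211}},\quad
P_{12}=g_2\hat\beta\,X\cdot Z.
\]
In the new variables, the gradients in the equations for $X,Z,\hat\alpha,\hat\beta$ carry the factors $1,\vartheta^{-2},\vartheta^{10},\vartheta^4$. Hence
\begin{align*}
\dot X&=(\Gamma_{112}g_1\hat\alpha+\Gamma_{122}g_2\hat\beta)Z+O(\vartheta^2),
&\dot{\hat\alpha}&=2\hat\alpha-2\hat\alpha^2+O(\vartheta^6),\\
\dot Z&=-2Z+\vartheta^{-2}(\Gamma_{211}g_1\hat\alpha+\Gamma_{212}g_2\hat\beta)X+\hat Q(X,\hat\alpha),
&\dot{\hat\beta}&=-2\hat\beta+2\hat\alpha^2+O(\vartheta^4).
\end{align*}
The substitution $\hat\alpha=1+\vartheta^4\alpha$, $\hat\beta=1+\vartheta^3\beta$ gives the claim.
\end{proof}

The limiting systems in Lemma \ref{lem:second} contain every vector field as their slow part. We call a matrix \emph{standard} if it is a direct sum of blocks $(-2)$ and $\left(\begin{smallmatrix}0&1\\-1&-2\end{smallmatrix}\right)$. There is an absolute constant $M\ge1$ such that every standard matrix $A_0$ satisfies
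\begin{equation}\label{eq:M}
|e^{\tau A_0}|\le M\min\{1,\tau^{-\frac12}\}e^{-\tau/2}\qquad\text{for }\tau>0.
\end{equation}
All $C^r$ norms below are formed with the operator norms of the derivatives.

\begin{lemma}\label{lem:slow}
Let $f\in C^\infty(\R^d;\R^d)$, $r\in\N$ and $\delta>0$. There are $D\ge d$, a polynomial map $Q$ of degree at most two, a number $\nu\in(0,1)$, and smooth coordinates $(x,y)\in 3B\times\R^{2D-d}$ on an open subset of $\R^{2D}$, in which the system $\dot X=Z$, $\dot Z=-2Z+Q(X)$ reads
\[
\dot x=\nu(\tilde f(x)+y_0),\qquad\dot y=A_0y+G_0(x,y).
\]
Here $y_0\in\R^d$ is the first block of $y$, the matrix $A_0$ is standard, and $\|\tilde f-f\|_{C^r(\overline B)}\le\delta$. On $\{|x|\le2,\ |y|\le2\}$, both $\nu(\tilde f+y_0)$ and $G_0$ have $C^{r+1}$ norm at most $\delta$. The change of coordinates is bi-Lipschitz on $\{|x|\le2\}$.
\end{lemma}
\begin{proof}
Fix $\delta'\in(0,\frac14)$. Consider the closed span in $C^r(\overline B)$ of the functions $(1-\xi\cdot x)^{-1}$ with $|\xi|\le\delta'$. It contains their $\xi$-derivatives at $\xi=0$, hence all polynomials, and so it is the whole space. Thus there are $\xi_j,f_j\in\R^d$, $j=1,\dots,J$, with $|\xi_j|\le\delta'$, such that
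\[
\tilde f=\sum_{j=1}^Jg_jf_j,\qquad g_j(x)=\frac1{1-\xi_j\cdot x},
\]
is $\delta$-close to $f$. Put $D=d+J$, write $X=(x,w)$ and $Z=(z,\zeta)$, and let
\[
Q(x,w)=\Big(2\nu\sum_jw_jf_j,\ \big(1-(1-\xi_j\cdot x)w_j\big)_{j\le J}\Big).
\]
For $\theta>0$ define the coordinates $y=(y_0,(y_j,y_j^*)_{j\le J})$ by
\[
z=\nu(\tilde f(x)+y_0),\qquad w_j=g_j(x)+\theta y_j,\qquad\zeta_j=\theta y_j^*.
\]
Then $\dot x=\nu(\tilde f+y_0)$ and
\begin{align*}
\dot y_0&=-2y_0+2\theta\sum_jy_jf_j-\nu D\tilde f\,(\tilde f+y_0),\\
\dot y_j&=y_j^*-\nu\theta^{-1}\na g_j\cdot(\tilde f+y_0),\\
\dot y_j^*&=-y_j-2y_j^*+(\xi_j\cdot x)y_j .
\end{align*}
The bilinear map $(x,y)\mapsto((\xi_j\cdot x)y_j)_j$ has norm at most $\delta'$, whatever $J$ is. So all estimates hold if we choose first $\delta'$, then $\theta$, and then $\nu$ sufficiently small.
\end{proof}

\section{Reduction to an invariant manifold}\label{sec:red}
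The next lemma is a classical invariant manifold theorem, cf.\ \cite[Section 6.1]{Henry}. We include the proof because we need constants that do not depend on the spaces involved.

\begin{lemma}\label{lem:im}
Let $r\in\N$ and $M\ge1$. There are $\delta_0>0$ and $C_0\geq1$, depending only on $r$ and $M$, with the following property. Let $\Y\hookrightarrow\Y_0$ be Hilbert spaces, and let $S(\tau)=e^{\tau\mathbf A}$ be a strongly continuous semigroup on both, with
\begin{equation}\label{eq:S}
\|S(\tau)\|_{\Y\to\Y}\le Me^{-\tau/2},\qquad\|S(\tau)\|_{\Y_0\to\Y}\le M\tau^{-\frac12}e^{-\tau/2}.
\end{equation}
Let $F\colon\R^d\times\Y\to\R^d$ and $G\colon\R^d\times\Y\to\Y_0$ have $C^{r+1}$ norms at most $\delta\le\delta_0$. Then there is $h\in C^r(\R^d;\Y)$ with $\|h\|_{C^r}\le C_0\delta$ whose graph is invariant under
\[
\dot x=F(x,y),\qquad\dot y=\mathbf Ay+G(x,y).
\]
For each mild solution $(x,y)$ there is a solution $(\bar x,h(\bar x))$ on the graph such that, for $\tau\ge0$,
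\begin{equation}\label{eq:track}
|x(\tau)-\bar x(\tau)|+\|y(\tau)-h(\bar x(\tau))\|_\Y\le C_0e^{-\tau/4}\|y(0)-h(x(0))\|_\Y .
\end{equation}
\end{lemma}
\begin{proof}
Constants $C$ depend only on $r$ and $M$. The closed unit ball of $C^{r,1}(\R^d;\Y)$ is complete for the supremum norm. For $h$ in this ball, let $\varphi^h_\tau$ be the flow of $\dot x=F(x,h(x))$, and define
\[
(\mathcal Kh)(x)=\int_0^\infty S(\tau)\,G\big(\varphi^h_{-\tau}(x),h(\varphi^h_{-\tau}(x))\big)\,d\tau .
\]
By Gronwall's lemma, the derivatives of $\varphi^h_{-\tau}$ of orders $1,\dots,r$, and the Lipschitz constant of the last one, are bounded by $Ce^{C\delta\tau}$. Also, $\|\varphi^h_{-\tau}-\varphi^{h'}_{-\tau}\|_\infty\le Ce^{C\delta\tau}\|h-h'\|_\infty$. For small $\delta_0$, \eqref{eq:S} therefore gives
\[
\|\mathcal Kh\|_{C^{r,1}}\le C\delta,\qquad\|\mathcal Kh-\mathcal Kh'\|_\infty\le C\delta\|h-h'\|_\infty.
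\]
So $\mathcal K$ has a fixed point $h$. Its graph is invariant by the variation-of-constants formula.

Given a solution $(x,y)$, consider the following equations for $(p,p')$:
\begin{align*}
p(\tau)&=-\int_\tau^\infty\big(F(x+p,y+p')-F(x,y)\big)\,d\tau',\\
p'(\tau)&=S(\tau)\big(h(x(0)+p(0))-y(0)\big)+\int_0^\tau S(\tau-\tau')\big(G(x+p,y+p')-G(x,y)\big)\,d\tau'.
\end{align*}
In the norm $\sup_{\tau\ge0}e^{\tau/4}(|p|+\|p'\|_\Y)$, the right-hand side has Lipschitz constant at most $C\delta$. Its value at $0$ has norm at most $M\|y(0)-h(x(0))\|_\Y$. The fixed point gives a solution $(x+p,y+p')$ that starts on the graph, and \eqref{eq:track} follows.
\end{proof}

We can now reduce both theorems to a question about the Neumann Laplacian.

\begin{proposition}\label{prop:main}
Let $d,r,\eta,f$ be as in Definition \ref{def:realize}. There is an even number $N$, independent of $\kappa$ and $\mu$, with the following property. If \eqref{eq:turing} and \eqref{eq:generic} hold and $\cF$ is $N$-versal, then \eqref{eq:sys} realizes $f$ with accuracy $\eta$ in $C^r$ in some $\Om\in\cF$.
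\end{proposition}
\begin{proof}
We may assume that $\eta$ is so small that all fields $\eta$-close to $f$ are dissipative. Take $M$ from \eqref{eq:M}, and $\delta_0,C_0$ from Lemma \ref{lem:im}. Let $\delta>0$ be a number that will be fixed in terms of $r$ and $\eta$ only. Take $D,Q,\nu,\tilde f$ from Lemma \ref{lem:slow}, and put $N=2D+2$.

\emph{Choice of the domain.} For $\vartheta\in(0,1)$ take $\sigma$ and $T$ from Lemma \ref{lem:second}, and choose $\varrho>0$ with $|\varrho T|<\delta_*$. Since the zeros of $s_+$ are simple, for small $\eps>0$ there are $\lambda_i=q_{\iota(i)}+O(\eps)$ with
\[
s_+(\lambda_i)=\eps\sigma_i,\qquad i\le N.
\]
Let $\Om\in\cF$ be a domain that corresponds to these eigenvalues and to the tensor $\varrho T$.

\emph{Rescaling.} We substitute
\begin{equation}\label{eq:subst}
\tau=\eps t,\qquad W=\frac\eps\varrho\,\widetilde W,\qquad\widetilde W=\sum_{i\le N}a_iE_i+\eps^{\frac14}W^s,\qquad W^s\in\X^s.
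\end{equation}
Then \eqref{eq:sys} is equivalent to
\[
\dot a_i=\sigma_ia_i+\varrho^{-1}\pi_i\cB(\widetilde W),\qquad
\dot W^s=\eps^{-1}\cA W^s+\varrho^{-1}\eps^{-\frac14}\Pi\cB(\widetilde W).
\]
By Lemmata \ref{lem:linear} and \ref{lem:quadratic}, the right-hand side of the first equation differs from that of \eqref{eq:amp} by a quadratic map of $(a,W^s)$ whose norm tends to zero as $\eps\to0$.

Let $\Y=\R^{N-d}\times\X^s$ and $\Y_0=\R^{N-d}\times\X_0^s$, where the norm of $\X_0^s$ is multiplied by $(\eps/s_*)^{1/2}$. In this norm, the nonlinear term in the equation for $W^s$ is a quadratic map of size $O(\eps^{1/4})$.

We pass to the coordinates of Lemma \ref{lem:second}, and then to those of Lemma \ref{lem:slow}. We append $\alpha$, $\beta$ and $W^s$ to the vector $y$, so that now $y\in\Y$. This gives
\begin{equation}\label{eq:final}
\dot x=\nu\big(\tilde f(x)+y_0+R(x,y)\big),\qquad\dot y=\mathbf Ay+G(x,y),
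\end{equation}
where $\mathbf A$ is the direct sum of a standard matrix and $\eps^{-1}\cA|_{\X^s}$. By \eqref{eq:M} and Lemma \ref{lem:linear}, $\mathbf A$ satisfies \eqref{eq:S} as soon as $\eps\le s_*$.

The coordinates of Lemma \ref{lem:slow} do not depend on $\vartheta$ or $\eps$, and those of Lemma \ref{lem:second} do not depend on $\eps$. Choosing first $\vartheta$ and then $\eps$ small, we therefore achieve
\[
\|R\|_{C^{r+1}}\le\delta,\qquad\|G\|_{C^{r+1}}\le2\delta\qquad\text{on }K=\{|x|\le2,\ \|y\|_\Y\le2\}.
\]
By \eqref{eq:subst} we may also assume that $u$ and $v$ are positive for all states in $K$.

\emph{The manifold.} Multiply $G$ and the right-hand side of the $x$-equation by $\chi(|x|)\chi(\|y\|_\Y)$. Here $\chi$ is a fixed smooth function that equals $1$ on $[0,\frac32]$ and vanishes on $[2,\infty)$. The resulting maps have $C^{r+1}$ norms at most $C\delta$. Here and in the rest of this paragraph $C$ depends only on $r$. For small $\delta$, Lemma \ref{lem:im} gives an invariant graph with $\|h\|_{C^r}\le C\delta\le\frac14$. Let $h_0$ be the $y_0$-component of $h$. Over $\overline B$ the cut-off is inactive on the graph, and the flow there is
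\[
\dot x=\nu f_*(x),\qquad f_*(x)=\tilde f(x)+h_0(x)+R(x,h(x)).
\]
Thus $\|f_*-f\|_{C^r(\overline B)}\le C\delta$, and we fix $\delta$ so that this is less than $\eta$. Let $\Phi(x)$ be the state $(u,v)$ with coordinates $(x,h(x))$. Then (i) of Definition \ref{def:realize} holds with $\omega=\eps\nu$.

\emph{Attraction.} Let $\cU$ be the open set of states with
\[
|x|+4C_0\|y-h(x)\|_\Y<1.
\]
For a solution of the cut-off system that starts in $\cU$, \eqref{eq:track} shows that $\bar x(0)\in B$. Since $f_*$ is dissipative, $\bar x$ stays in $B$. By \eqref{eq:track} again, $|x|\le\frac54$ and $\|y\|_\Y\le\frac12$ for all times. So the cut-off is never active, and we have a global, positive, bounded mild solution of \eqref{eq:sys}. It is classical by parabolic regularity.

Finally, the coordinates are bi-Lipschitz and $h$ is Lipschitz. Hence $\|y(0)-h(x(0))\|_\Y$ is bounded by a constant times $\dist_\X((u_0,v_0),\Phi(B))$, and \eqref{eq:track} gives (ii).
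\end{proof}

\section{Prescribing eigenvalues and triple products}\label{sec:degree}
It remains to construct versal families. In both constructions, a finite part of the spectrum is described by a symmetric operator $\Xi(c)$ on a fixed Euclidean space $\mathbb E$, and the triple products by a symmetric trilinear form $\cT(c)$ on $\mathbb E$. The parameter $c$ describes the domain.

\begin{lemma}\label{lem:degree}
Let $\cC$ be a compact neighbourhood of a point $c_0$ in a finite-dimensional space, and let $\Xi_0,\cT_0$ be of class $C^1$ on $\cC$. Let $(e_i)$ be an orthonormal eigenbasis of $\Xi_0(c_0)$, with eigenvalues $\lambda_i^0$. Assume:
\begin{itemize}
\item[(a)] $D\Xi_0(c_0)$ is a bijection onto the symmetric operators on $\mathbb E$.
\item[(b)] $\cT_0(c_0)(e_i,e_j,e_k)=0$ for $i,j,k\le N$.
\item[(c)] For each tensor $T'$ there are vectors $e_1',\dots,e_N'$ orthogonal to $e_1,\dots,e_N$, with $e_k'$ in the same eigenspace as $e_k$, such that $\cT_0(c_0)(e_i,e_j,e_k')=T'_{ijk}$ for $i,j,k\le N$.
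\end{itemize}
Then there is $\delta_1>0$ with the following property. Let $(\Xi,\cT)$ be continuous and uniformly $\delta_1$-close to $(\Xi_0,\cT_0)$ on $\cC$. Let $|\lambda_i-\lambda_i^0|\le\delta_1$ for all $i\le\dim\mathbb E$, and let $|T|\le\delta_1$. Then there are $c\in\cC$ and an orthonormal basis $(\tilde e_i)$ of $\mathbb E$ with
\[
\Xi(c)\tilde e_i=\lambda_i\tilde e_i\quad\text{for all }i,\qquad
\cT(c)(\tilde e_i,\tilde e_j,\tilde e_k)=T_{ijk}\quad\text{for }i,j,k\le N.
\]
\end{lemma}
\begin{proof}
Choose the $e_k'$ linearly in $T'$, and put $O(T')=\exp\sum_{k\le N}(e_k'e_k^\top-e_ke_k'^\top)$. This operator is orthogonal and commutes with $\Xi_0(c_0)$, and $Oe_k=e_k+e_k'+O(|T'|^2)$ for $k\le N$. With $L=\sum_i\lambda_ie_ie_i^\top$, consider the map
\[
(c,T')\mapsto\Big(\Xi(c)-OLO^\top,\ \big(\cT(c)(Oe_i,Oe_j,Oe_k)-T_{ijk}\big)_{i,j,k\le N}\Big).
\]
For $(\Xi,\cT,\lambda,T)=(\Xi_0,\cT_0,\lambda^0,0)$ it vanishes at $(c_0,0)$. Its derivative there is block triangular, with the invertible diagonal blocks $D\Xi_0(c_0)$ and $3\,\mathrm{Id}$. So its Brouwer degree on a small ball around $(c_0,0)$ is nonzero. For small $\delta_1$ the perturbed map has the same degree, and hence a zero. Take $\tilde e_i=Oe_i$.
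\end{proof}

To verify (b) and (c) we will use the frequencies $m_i=2^{N+1}+2^i$, $i=1,\dots,N$. They satisfy
\begin{equation}\label{eq:sidon}
\begin{gathered}
\pm m_i\pm m_j\pm m_k\neq0\quad\text{for all choices of signs},\\
m_i+m_j=\pm m_{i'}\pm m_{j'}\quad\text{only if both signs are $+$ and }\{i,j\}=\{i',j'\}.
\end{gathered}
\end{equation}

\section{Networks of chambers. Proof of Theorem \ref{thm:one}}\label{sec:net}
Let $V\in\N$, $V\ge2$. Choose $V$ points in $\R^3$, no four of them coplanar. After a dilation, the closed balls $\overline B_v$ of volume one around them are disjoint, and the segment between any two centres meets no third ball. Let $L_{vw}=\dist(B_v,B_w)$, and let $\cC$ be a closed ball of vectors $c=(c_{vw})_{v<w}$ with positive entries.

For small $\rho>0$, join each pair $B_v,B_w$ by a circular cylinder around that segment, with cross-section of area $\rho^2c_{vw}L_{vw}$. Near a junction, the union has the form $\{\min(d_1,d_2)<0\}$, where $d_1,d_2$ are the signed distances to the sphere and to the cylinder. We round off the edge by using $\rho\,\mathrm m(d_1/\rho,d_2/\rho)$ in place of the minimum. Here $\mathrm m\le\min$ is a fixed smooth concave function, nondecreasing in both arguments, that equals the minimum when its arguments differ by at least one.

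The resulting domains $D_{\rho,c}$ are smooth and depend smoothly on $c$. After magnification by $1/\rho$ they are uniformly Lipschitz near the tubes.

Let $\mathbb E=\one^\perp\subset\R^V$, where $\one=(1,\dots,1)$. Define the graph Laplacian $\cL(c)$ and the trilinear form $\cT_0$ by
\[
\cL(c)a\cdot a=\sum_{v<w}c_{vw}(a_v-a_w)^2,\qquad\cT_0(a,a,a)=\sum_va_v^3 .
\]
The off-diagonal entries of $\cL(c)$ are $-c_{vw}$. So $c\mapsto\cL(c)|_{\mathbb E}$ is a linear bijection from $\R^{V(V-1)/2}$ onto the symmetric operators on $\mathbb E$.

Convergence of the low eigenvalues to those of $\cL(c)$ is well known \cite{CdV87,JM}. We need the following version, which includes the triple products.

\begin{lemma}\label{lem:tubes}
Let $0=\lambda^{(1)}<\lambda^{(2)}\le\dots$ be the Neumann eigenvalues of $D_{\rho,c}$, and let $\mathcal E$ be the span of the eigenfunctions for $\lambda^{(2)},\dots,\lambda^{(V)}$. As $\rho\to0$, we have $\rho^{-2}\lambda^{(V+1)}\to\infty$ uniformly in $c\in\cC$. For small $\rho$ there are isometries $J\colon\mathcal E\to\mathbb E$ such that
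\[
\Xi_\rho(c)=J(-\rho^{-2}\Delta)J^{-1},\qquad\cT_\rho(c)(a,a,a)=\int_{D_{\rho,c}}(J^{-1}a)^3
\]
are continuous in $c$ and converge uniformly to $\cL(c)|_{\mathbb E}$ and $\cT_0$.
\end{lemma}
\begin{proof}
All estimates are uniform in $c$. Cover each tube, with its junctions, by a chain of $O(1/\rho)$ cells of diameter $O(\rho)$ and bounded overlap. The two end cells contain the junctions, and the others are congruent pieces of the cylinder. We arrange that neighbouring cells, as well as an end cell and its ball, overlap in a volume of order $\rho^3$.

On each cell or ball $U$ we have the scale-invariant Sobolev--Poincar\'e inequality
\[
\|\phi-\langle\phi\rangle_U\|_{L^6(U)}\le C\|\na\phi\|_{L^2(U)},
\]
where $\langle\phi\rangle_U$ is the mean over $U$. Hence the means over neighbouring sets $U,U'$ differ by at most $C\rho^{-1/2}\|\na\phi\|_{L^2(U\cup U')}$.

Suppose that $\|\phi\|_{L^2}\le1$ and $\|\na\phi\|_{L^2}\le C'\rho$ for some fixed $C'$, and put $\phi_v=\langle\phi\rangle_{B_v}$. The means over the first two cells next to $B_v$ are $\phi_v+O(\rho^{1/2})$. Summing along the chain with the Cauchy--Schwarz inequality shows that all means are $O(1)$. So the integral of $\phi^6$ over the tubes is $O(\rho^2)$, and
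\begin{equation}\label{eq:moments}
\int_{D_{\rho,c}}\phi^p=\sum_v\phi_v^p+o(1)\qquad\text{for }p=1,2,3.
\end{equation}
Next, integrate along the axis of a tube. The squared difference of the means over its first and last cylindrical cell is at most $(\rho^2c_{vw})^{-1}$ times the integral of $|\na\phi|^2$ over the tube. Therefore
\begin{equation}\label{eq:lower}
\rho^{-2}\int_{D_{\rho,c}}|\na\phi|^2\ge\sum_{v<w}c_{vw}(\phi_v-\phi_w)^2-o(1).
\end{equation}

Conversely, take test functions that are constant on each ball and its junctions, and linear along the cylinders. By the min--max principle, $\rho^{-2}\lambda^{(j)}$ is at most the $j$-th eigenvalue of $\cL(c)$ plus $o(1)$, for each $j\le V$.

If $\rho^{-2}\lambda^{(V+1)}$ stayed bounded along a sequence, then by \eqref{eq:moments} the map $\phi\mapsto(\phi_v)_v$ would be injective on a space of dimension $V+1$. This is impossible, which proves the first claim.

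Let $\pi\phi$ be the orthogonal projection of $(\phi_v)_v$ onto $\mathbb E$. By \eqref{eq:moments} with $p=1,2$, the map $\pi\colon\mathcal E\to\mathbb E$ is an isometry up to $o(1)$. We put $J=\pi(\pi^*\pi)^{-1/2}$. Continuity in $c$ follows from the smooth dependence of the domain on $c$ and from the spectral gaps on both sides of $\mathcal E$. Convergence of $\cT_\rho$ is \eqref{eq:moments} with $p=3$. Finally, $\Xi_\rho\ge\cL|_{\mathbb E}-o(1)$ by \eqref{eq:lower}, and $\tr\Xi_\rho\le\tr\cL+o(1)$ by the upper bounds for the eigenvalues. Together these give $\Xi_\rho\to\cL|_{\mathbb E}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
By Proposition \ref{prop:main}, it suffices to construct an $N$-versal family for each even $N$.

\emph{A triangle.} For an orthonormal basis $\psi_-,\psi_+$ of $(1,1,1)^\perp\subset\R^3$, let
\[
\cL_3=\tfrac{q_-}2\,\psi_-\psi_-^\top+\big(q_+-\tfrac{q_-}2\big)\psi_+\psi_+^\top .
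\]
For $\psi_-=(1,1,-2)/\sqrt6$ and $\psi_+=(1,-1,0)/\sqrt2$, all off-diagonal entries of $\cL_3$ are negative. This remains true after a small rotation of the basis. Let $\psi_1,\psi_2$ be the vectors $\psi_\pm$, labelled in the same way as $q_1,q_2$.

In a suitable complex coordinate on the plane $(1,1,1)^\perp$, the form $\sum_va_v^3$ is $6^{-1/2}\re z^3$. So the numbers $t_{lmn}=\sum_v\psi_l(v)\psi_m(v)\psi_n(v)$ are of the form $\pm6^{-1/2}\cos3\theta$ or $\pm6^{-1/2}\sin3\theta$, where $\theta$ is the argument of $\psi_1$. We fix a small rotation for which all of them are nonzero.

\emph{The graph.} Let $K>4m_N$ and $V=3K$, and identify $\R^V$ with $\R^3\otimes\R^{\Z/K\Z}$. The matrix
\[
\cL_3\otimes I+\tfrac{q_-}2\big(I-\tfrac1V\one\one^\top\big)
\]
annihilates $\one$ and has negative off-diagonal entries. Hence it equals $\cL(c_0)$ for a vector $c_0$ with positive entries. On $\mathbb E$ it has the eigenvalue $q_l$ on $\psi_l\otimes\R^{\Z/K\Z}$ for $l=1,2$, and the eigenvalue $q_-/2$ on the remaining directions.

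Put $\chi_i(z)=\sqrt{2/K}\cos(2\pi m_iz/K)$ and $e_i=\psi_{\iota(i)}\otimes\chi_i$ for $i\le N$, and complete these vectors to an orthonormal eigenbasis. Since $K>4m_N$, the relations \eqref{eq:sidon} also hold modulo $K$. So the products $\chi_i\chi_j$, $i\le j$, are linearly independent and orthogonal to every $\chi_k$. This gives (b) of Lemma \ref{lem:degree}. For (c), choose $\chi_k'$ in the span of these products with
\[
\sum_z\chi_i(z)\chi_j(z)\chi_k'(z)=T'_{ijk}/t_{\iota(i)\iota(j)\iota(k)},
\]
and put $e_k'=\psi_{\iota(k)}\otimes\chi_k'$. Condition (a) was noted above.

\emph{The domains.} Let $\cC$ be a small closed ball around $c_0$, and take $\delta_1<q_-/2$ from Lemma \ref{lem:degree}. By Lemma \ref{lem:tubes}, we can fix $\rho<1$ such that $(\Xi_\rho,\cT_\rho)$ is $\delta_1$-close to its limit and $\rho^{-2}\lambda^{(V+1)}\ge q_++\delta_1$ on $\cC$.

Lemma \ref{lem:degree} then lets us prescribe $\lambda_1,\dots,\lambda_N$ and $T$. At the same time we move the unused eigenvalues from $q_-$ to $q_--\delta_1$ and from $q_+$ to $q_++\delta_1$, and we keep those at $q_-/2$. Dilation by $\rho$ multiplies eigenvalues by $\rho^{-2}$ and triple products by $\rho^{-3/2}$. Hence $\cF=\{\rho D_{\rho,c}:c\in\cC\}$ is $N$-versal.
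\end{proof}

\section{Perturbations of a ball. Proof of Theorem \ref{thm:two}}\label{sec:ball}
Let $\mathbb B$ be the unit ball of $\R^3$, and let $H_\ell$ be the space of real spherical harmonics of degree $\ell\ge1$. Let $z_\ell$ be the first positive zero of $j_\ell'$, where $j_\ell$ is the spherical Bessel function. The functions $j_\ell(z_\ell|\xi|)Y(\xi/|\xi|)$ with $Y\in H_\ell$ are Neumann eigenfunctions of $\mathbb B$ with eigenvalue $z_\ell^2$. Their radial factor is the ground state in this angular sector. So it is positive for $0<|\xi|\le1$, and the Rayleigh quotient shows that
\begin{equation}\label{eq:zl}
z_\ell^2>\ell(\ell+1).
\end{equation}
We use the classical fact that Legendre polynomials satisfy
\begin{equation}\label{eq:adams}
\int_{-1}^1P_lP_mP_n>0\qquad\text{if $l+m+n$ is even and }|l-m|\le n\le l+m,
\end{equation}
see \cite[Section 34.3]{DLMF}. The next statement is also known \cite{HPS}. In dimension three its proof is short.

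\begin{lemma}\label{lem:simple}
The eigenvalue $z_\ell^2$ has multiplicity exactly $2\ell+1$.
\end{lemma}
\begin{proof}
By the explicit formula for the spherical Hankel functions, $j_\ell'(z)=\re(p_\ell(1/z)e^{iz})$, where $p_\ell$ is a polynomial with coefficients in $\mathbb Q(i)$ and
\[
p_\ell(s)=(-i)^\ell s\Big(1+i\big(1+\tfrac{\ell(\ell+1)}2\big)s+O(s^2)\Big).
\]
It has no positive zero, because the Wronskian of the two spherical Bessel functions does not vanish.

Suppose that $j_\ell'(z)=j_{\ell'}'(z)=0$ with $z>0$ and $\ell'\ne\ell$. Then $\im(p_\ell\overline{p_{\ell'}})$ vanishes at $1/z$. This polynomial has rational coefficients. It is not zero, since the coefficients of $s^2$ and $s^3$ in $p_\ell\overline{p_{\ell'}}$ are not both real. So $z$ is algebraic, and then so is $e^{2iz}=-\overline{p_\ell(1/z)}/p_\ell(1/z)$. This contradicts Lindemann's theorem.
\end{proof}

Let $\cH=H_0\oplus H_2\oplus\dots\oplus H_{2\ell}$. For small $c\in\cH$, the domain
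\[
\Om_c=\{s\theta:\ \theta\in S^2,\ 0\le s<1+c(\theta)\}
\]
is strictly convex and has real-analytic boundary. It is the image of $\mathbb B$ under the diffeomorphism $\Psi_c(\xi)=(1+c(\xi))\xi$, where $c$ is extended as a harmonic polynomial.

\begin{lemma}\label{lem:hadamard}
For small $c$, the domain $\Om_c$ has exactly $2\ell+1$ Neumann eigenvalues in a fixed open interval around $z_\ell^2$. The span of their eigenfunctions can be identified isometrically with $\mathbb E=H_\ell$ in such a way that the operator $\Xi_0(c)$ representing $-\Delta$ and the form $\cT_0(c)$ of triple products are smooth in $c$. Moreover, $D\Xi_0(0)$ is bijective, and $\cT_0(0)(Y,Y,Y)$ is a positive multiple of $\int_{S^2}Y^3$.
\end{lemma}
\begin{proof}
Pull back the Dirichlet form and the $L^2$ product of $\Om_c$ by $\Psi_c$. This gives bounded forms $\mathfrak a_c$ and $\mathfrak m_c$ on $H^1(\mathbb B)$ that depend analytically on $c$. The compact operator $(\mathfrak a_c+\mathfrak m_c)^{-1}\mathfrak m_c$ has the eigenvalues $(1+\lambda)^{-1}$. By Lemma \ref{lem:simple}, its Riesz projection for the eigenvalues near $(1+z_\ell^2)^{-1}$ has rank $2\ell+1$, and it is analytic in $c$.

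Let $(Y_a)$ be an orthonormal basis of $H_\ell$, and let $\psi_a$ be the corresponding normalized eigenfunctions of $\mathbb B$. Project them and orthonormalize with respect to $\mathfrak m_c$. This gives a smooth basis $\psi_a^c\in H^1(\mathbb B)\subset L^3(\mathbb B)$, and hence smooth maps $\Xi_0$ and $\cT_0$. The statement on $\cT_0(0)$ holds because the radial factor is positive.

We have $\Xi_0(c)_{ab}-z_\ell^2\delta_{ab}=(\mathfrak a_c-z_\ell^2\mathfrak m_c)(\psi_a^c,\psi_b^c)$. Since $(\mathfrak a_0-z_\ell^2\mathfrak m_0)(\psi_a,\cdot)=0$, the derivative at $c=0$ does not change if $\psi_a^c$ is replaced by $\psi_a\circ\Psi_c$. Here $\psi_a$ is regarded as a smooth function on $\R^3$. Therefore
\[
(D\Xi_0(0)c)_{ab}=\int_{S^2}c\,\big(\na\psi_a\cdot\na\psi_b-z_\ell^2\psi_a\psi_b\big)
=k_0\int_{S^2}(\mathcal Dc)\,Y_aY_b ,
\]
where $k_0>0$ and $\mathcal D=\frac12\Delta_{S^2}+\ell(\ell+1)-z_\ell^2$. In the last step we used $\partial_\nu\psi_a=0$ and $\na Y_a\cdot\na Y_b=(\frac12\Delta_{S^2}+\ell(\ell+1))(Y_aY_b)$. By \eqref{eq:zl}, $\mathcal D$ is a bijection of $\cH$.

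The products $Y_aY_b$ span a rotation-invariant subspace of $\cH$. It contains $P_\ell(\theta_3)^2$, which by \eqref{eq:adams} has a nonzero component in each of the inequivalent irreducible summands $H_{2j}$. So this subspace is $\cH$, and $D\Xi_0(0)$ is injective. It is bijective because $\dim\cH=(\ell+1)(2\ell+1)$ is the dimension of the space of symmetric operators on $H_\ell$.
\end{proof}

\begin{lemma}\label{lem:frame}
For given $N$ and all sufficiently large even $\ell$, there are orthonormal $e_1,\dots,e_N\in H_\ell$ such that the $L^2$ projections of the products $e_ie_j$, $i\le j$, onto $H_\ell$ are linearly independent and orthogonal to $e_1,\dots,e_N$.
\end{lemma}
\begin{proof}
Let $Y^m$, $|m|\le\ell$, be the usual complex spherical harmonics of degree $\ell$. The ladder operators $L_\pm$ are derivations with $\int_{S^2}L_\pm g=0$ for all smooth $g$, and
\[
L_\pm Y^m=\sqrt{(\ell\mp m)(\ell\pm m+1)}\,Y^{m\pm1}.
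\]
By \eqref{eq:adams}, for even $\ell$ we may define
\[
t_\ell(m,m')=\int_{S^2}Y^mY^{m'}Y^{-m-m'}\Big/\int_{S^2}(Y^0)^3 .
\]
Apply $L_\pm$ to $Y^mY^{m'}Y^{-m-m'\mp1}$ and integrate. For fixed $m,m'$ and $\ell\to\infty$, this gives
\[
(1+o(1))\,t_\ell(m\pm1,m')+(1+o(1))\,t_\ell(m,m'\pm1)+(1+o(1))\,t_\ell(m,m')=0 .
\]
The triples of points in these relations form a triangulation of the plane with vertex set $\Z^2$. In each triangle, the values at two vertices determine the third. Since $t_\ell(0,0)=1$ and $t_\ell(1,0)=t_\ell(0,1)$, the latter value tends to $-\frac12$. Passing from one triangle to the next across common edges, we find that every $t_\ell(m,m')$ converges and that
\[
\lim_{\ell\to\infty}t_\ell(m,m')=\cos\frac{2\pi(m-m')}3\neq0 .
\]
Indeed, this function has the right values on the first triangle, and its sum over each triangle is zero.

Now put $e_i=\sqrt2\re Y^{m_i}$. By \eqref{eq:sidon}, $\int_{S^2}e_ie_je_k=0$. Also by \eqref{eq:sidon}, the integral $\int_{S^2}e_{i'}e_{j'}Y^{-m_i-m_j}$ vanishes unless $\{i',j'\}=\{i,j\}$. In that case it is a nonzero multiple of $t_\ell(m_i,m_j)$, which is nonzero for large even $\ell$. This proves the linear independence.
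\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Take $N$ from Proposition \ref{prop:main}, and take $\ell$ and $e_1,\dots,e_N$ from Lemma \ref{lem:frame}. Let $\cC\subset\cH$ be a closed ball around $c_0=0$ so small that Lemma \ref{lem:hadamard} applies, all $\Om_c$ are strictly convex, and $\|c\|_{C^r}<\eta$ on $\cC$.

Condition (a) of Lemma \ref{lem:degree} holds by Lemma \ref{lem:hadamard}. Conditions (b) and (c) hold by Lemma \ref{lem:frame}, since $\Xi_0(0)=z_\ell^2I$ and we can choose $e_k'$ in the span of the projected products. We apply Lemma \ref{lem:degree} with $(\Xi,\cT)=(\Xi_0,\cT_0)$.

Put $q_T=\sqrt{\kappa_T(\mu)}$, and let $\cF=\{z_\ell q_T^{-1/2}\,\Om_c:c\in\cC\}$. Then there is $\delta_2>0$, independent of $\kappa$, with two properties. First, within $\cF$ we can prescribe the $2\ell+1$ eigenvalues of the cluster arbitrarily in $[q_T-\delta_2,q_T+\delta_2]$, together with any tensor $|T|\le\delta_2$ for the first $N$ eigenfunctions. Second, no other eigenvalue lies in this interval.

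As $\kappa\searrow\kappa_T(\mu)$, both $q_1$ and $q_2$ tend to $q_T$. Choose $\kappa_1$ such that $|q_\pm-q_T|<\delta_2/3$ and \eqref{eq:generic} hold for all $\kappa\in(\kappa_T(\mu),\kappa_1)$. For such $\kappa$, we place the $2\ell+1-N$ unused eigenvalues at $q_T+\delta_2$. This shows that $\cF$ is $N$-versal, and Proposition \ref{prop:main} completes the proof.
\end{proof}

\section{Chaotic attractors. Proof of Corollary \ref{cor:chaos}}
\begin{proof}[Proof of Corollary \ref{cor:chaos}]
After a dilation we may assume that $\Lambda\subset B$. We change the vector field outside a neighbourhood of $\Lambda$ so that it becomes dissipative, and call it $f$. Hyperbolic attractors are structurally stable, see \cite[Chapter 18]{KH}. Thus there is $\eta>0$ such that every field $\eta$-close to $f$ in $C^1$ has a hyperbolic attractor $\Lambda_*\subset B$ on which its flow is orbit equivalent to the flow on $\Lambda$.

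Apply Theorem \ref{thm:one} or Theorem \ref{thm:two} with this $\eta$ and $r=1$. By (i) of Definition \ref{def:realize}, the set $\Phi(\Lambda_*)$ is invariant and carries the required flow. If $(u_0,v_0)$ is close to $\Phi(\Lambda_*)$, then (ii) at $t=0$ shows that $x(0)$ is close to $\Lambda_*$. So $x(t)$ stays close to $\Lambda_*$ and converges to it. By (ii) again, $\Phi(\Lambda_*)$ is asymptotically stable in $\X$.

For the first example, let $\Lambda$ be a finite union of hyperbolic attracting cycles of a planar vector field. For the second, take the suspension of a hyperbolic automorphism of a torus of any dimension $n\ge2$. Embed this $(n+1)$-dimensional manifold in some $\R^d$, and extend the vector field so that it contracts strongly in the normal directions. The manifold is then a hyperbolic attractor. Its flow has no equilibria, is transitive, and has dense periodic orbits and positive topological entropy. Orbit equivalence preserves these properties.
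\end{proof}

\end{document}
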